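\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbf Z}\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}\newcommand{\C}{\mathbf C}
\newcommand{\PP}{\mathbf P}\newcommand{\m}{\mathfrak m}
\renewcommand{\O}{\mathcal O}\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}\newcommand{\K}{\mathcal K}
\newcommand{\U}{\mathcal U}\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}

\title{\bf Undecidability of the smoothing problem for normal crossing varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that no algorithm decides whether a proper $d$-semistable normal crossing variety over $\Q$ is smoothable, either formally or complex analytically. This holds in a fixed dimension, for cycles glued from copies of three fixed smooth projective rational varieties. The order at which the first obstruction appears admits no computable bound.
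\end{abstract}

\section{Introduction}
A {\it normal crossing variety} over a field $k$ is a connected algebraic scheme $X$ given \'etale locally by an equation $Z_1\cdots Z_l=0$ in an affine space. For proper $X$, the {\it smoothing problem} asks whether $X$ is a limit of nonsingular spaces. It can be posed at three levels.
\begin{itemize}
\item An {\it infinitesimal smoothing of order $n$} is a deformation over $k[t]/(t^{n+1})$ given \'etale locally by $Z_1\cdots Z_l=t$.
\item A {\it formal smoothing} is a compatible system of deformations over the rings $k[t]/(t^{n+1})$ whose relative singular subschemes are killed by a fixed power of $t$ (cf.\ \cite{Tz}).
\item For $k=\C$, an {\it analytic smoothing} is a proper flat family over a disc with central fiber $X$ and all other fibers smooth.
\end{itemize}

Friedman \cite{Fr} called $X$ {\it $d$-semistable} when $\mathcal T^1_X=\mathcal Ext^1(\Omega^1_X,\O_X)$ is the trivial line bundle on the singular locus. He showed that this is necessary for a smoothing with smooth total space, and sufficient for degenerate K3 surfaces. Kawamata--Namikawa \cite{KN}, and F.~Kato \cite{Ka} over any field, proved that it is equivalent to the existence of a log structure of semistable type. This settles the logarithmic form of the problem. What remains, as Kato points out, is to decide whether the obstructions to infinitesimal smoothing vanish.

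Smoothings are known to exist under vanishing hypotheses, or under hypotheses on the anticanonical class; see \cite{KN,Tz,CLM} and especially Felten--Filip--Ruddat \cite{FFR}. On the other hand, Persson--Pinkham \cite{PP} found $d$-semistable varieties with no smoothing. Vakil \cite{Va} showed that deformation spaces can have arbitrary singularities of finite type over $\Z$, but such spaces still have computable equations. So one might hope for a general criterion refining $d$-semistability. We show that no effective one exists.

For a word $w$ of length $|w|$ in the letters $0,1$, put $P=2|w|+2$ and write
\begin{equation}\label{word}
s_0s_1\cdots s_{P-1}=0^{|w|+1}\,w\,\#,\qquad s_{i+P}=s_i .
\end{equation}
Suppose that each of three varieties $X_0,X_1,X_\#$ contains two disjoint copies of one and the same divisor, marked $+$ and $-$. Let $X(w)$ be the cycle with components $X_{s_l}$ $(l\in\Z/P)$, in which the $+$ divisor of component $l+1$ is glued to the $-$ divisor of component $l$.

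\medskip\noindent{\bf Theorem} ({\it Theorem \ref{main}}) {\it
For every recursively enumerable set $H$ of words there are smooth projective rational varieties $X_0,X_1,X_\#$ over $\Q$, as above, with the following property. Every $X(w)$ is a proper $d$-semistable simple normal crossing variety, and the following are equivalent: $w\notin H$; $X(w)$ has infinitesimal smoothings of all orders; it has a formal smoothing; it has an analytic smoothing; it has an analytic smoothing with smooth total space.}

\medskip
Taking for $H$ the halting set, we obtain:

\medskip\noindent{\bf Corollary} ({\it Corollaries \ref{cor1} and \ref{cor2}}) {\it
In some fixed dimension, smoothability of proper $d$-semistable normal crossing varieties over $\Q$ is undecidable, and the order of the first obstruction has no computable bound. There is such a variety which is smoothable if and only if ZFC is consistent.}

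\medskip
Undecidable problems about morphisms of varieties have been derived from Hilbert's tenth problem \cite{Po,KC}. There the required morphism exists when a search terminates. Here the smoothing exists when a computation does {\it not} terminate, and the computation is carried out by the successive obstructions. I know of no earlier result of this kind. The varieties $X(w)$ are proper but need not be projective; see Remark \ref{scope}.

The mechanism is as follows. We take a cycle of toric fourfolds glued by a hyperbolic lattice automorphism $T$, with a vector bundle that splits into line bundles $L_\sigma$ on each component. When the cycle is smoothed, an extension class travels around it. On crossing a component through $L_\sigma$, its torus weight $m$ becomes $Tm+c_\sigma$. A rational curve in one component detects the weights on a certain affine hyperplane. The equation of this hyperplane compares two strings of digits, one written twice as fast as the other is read, and it is satisfied only by a terminating computation. Blowing up turns these data into a variety.

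Several ingredients are borrowed. Non-K\"ahler manifolds were built from periodic fans by Oda and Tsuchihashi \cite{Od,Ts}, and our gluing resembles that of Donaldson--Friedman \cite{DF}. The bundles $L_\sigma$ are variants of Thomsen's Frobenius summands \cite{Th}. Imposing conditions on deformations by blowing up goes back to Kodaira and Mumford, and is used in \cite{Va}.

In \S 2 we put the halting problem in a convenient form. The toric fourfold is built in \S 3 and its line bundles in \S 4. In \S 5 we compute the obstruction on a cycle of these fourfolds. The main theorem is proved in \S 6.

{\sc Conventions}: All constructions are made over $\Q$, and $k$ is $\Q$ or $\C$. By $(R,\m)$ we mean an Artinian local $k$-algebra with residue field $k$. For toric varieties we follow \cite{CLS}; a ray $\rho$ is identified with its primitive generator, and $D_\rho$ is its divisor. Projective bundles parametrize lines. If the poles of a rational section $f$ of a line bundle $L$ lie on two disjoint closed sets $Q_1,Q_2$, then $f$ is a \v Cech cocycle for the covering by their complements. We write $[f;Q_1,Q_2]\in H^1(L)$ for its class. It vanishes if all the poles lie on one of the $Q_i$.

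\section{A universal recursion}
Fix a recursively enumerable set $H$ of words in $0,1$. Given a map
$$\delta\colon\{0,1,\#\}\times\{1,\dots,q\}^2\longrightarrow\{1,\dots,q\}\times\{0,\dots,q\}$$
and a word $w$, define a sequence by
\begin{equation}\label{rec}
y_0=1,\qquad (y_{2i+1},y_{2i+2})=
\begin{cases}\delta(s_i,y_i,y_{2i})&\text{if }y_{2i}\ne0,\\ (0,0)&\text{if }y_{2i}=0.\end{cases}
\end{equation}
Either no term vanishes, or there is $J=J(w)$ such that $y_j\neq0$ exactly for $j<2J$. In the second case we say that the sequence {\it terminates}.

\begin{lem}\label{machine}
One can choose $q$ and $\delta$ so that {\rm(\ref{rec})} terminates if and only if $w\in H$.
\end{lem}
\begin{proof}
A {\it queue machine} has finitely many states and symbols. In one move it deletes the first symbol of its queue. According to this symbol and its state, it then either halts, or appends at most two symbols and changes state. Such machines simulate Turing machines: the queue holds the tape with the head position marked, and one pass through it performs one move (cf.\ \cite{SS,NW}). Take one which, started on the queue $w\#$, halts exactly when $w\in H$.

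Add a filler symbol. Call a {\it mode} either the mode ``loading'' or a pair consisting of a state and a pending symbol. Code the symbols and the modes by distinct integers $1,\dots,q$, with ``loading'' coded by $1$. We regard step $i$ of (\ref{rec}) as starting in mode $y_{2i}$, emitting the symbol $y_{2i+1}$, and ending in mode $y_{2i+2}$, where $0$ means halting. For even $i$ the argument $y_i$ is a mode. For odd $i$ it is the symbol emitted at step $(i-1)/2$. Thus $\delta$ sees the parity of $i$, and the emitted symbols come back once each, in order.

While loading, emit $s_i$; if $s_i=\#$, pass to the initial state with the filler pending. When loading ends, the symbols that have not yet come back spell $w\#$, by (\ref{word}). From then on, at an even step emit the pending symbol and replace it by the filler. At an odd step, if $y_i$ is the filler, emit it and keep the mode. Otherwise perform the move of the queue machine on $y_i$, emitting the first appended symbol and leaving the second pending; missing symbols are fillers. The remaining values of $\delta$ are arbitrary.
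\end{proof}

We fix $q$ and $\delta$ from now on.

\section{A toric fourfold}
Let $a\mapsto a'$ be the conjugation of $\Q(\sqrt2)$. Embed $M_0=\Z[\sqrt2]^2$ in $M_\R=\R^4$ by $(a,b)\mapsto(a,a',b,b')$. Let $N_\R$ be the dual space, with dual coordinates $(\alpha,\alpha',\beta,\beta')$. Its rational points are the $(x,x',y,y')$ with $x,y\in\Q(\sqrt2)$.

Consider five vectors $u_1,u_2,u_3,v_1,v_2$ that span $N_\R$ and have sum zero. Put
$$e=u_1+u_2+u_3=-v_1-v_2 .$$
Let $\Delta^+$ be the union of the two cones $\langle u_1,u_2,u_3,v_j\rangle$, and $\Delta^-$ the union of the three cones $\langle u_i,u_{i'},v_1,v_2\rangle$. Let $h$ be the linear form with $h(u_i)=0$ and $h(v_1)=1$. Put $g=g_+-g_-$, where
$$g_+=\beta+|\alpha|,\qquad g_-=3|\alpha'|+3\Big|\beta'-\frac{\beta'(e)}{\beta(e)}\beta\Big| .$$
We require the following.
\begin{itemize}
\item[(a)] $g<0$ on $\Delta^-\setminus0$, and $g>0$ on $\Omega\setminus0$, where $\Omega=\{\alpha'=\beta'=0,\ \beta\ge0\}$.
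\item[(b)] $\max(|\alpha|,\beta)>0$ on $\Delta^+\setminus0$.
\item[(c)] $\beta(u_i)>0>\beta(v_j)$, $\ \alpha(v_1)>0>\alpha(v_2)$, and $h(1,0,0,0)>0$.
\end{itemize}
These conditions are open, and they hold for the vectors
$$(0,1,1,0),\quad(0,0,1,1),\quad(0,-1,1,-1),\quad(1,0,-\tfrac32,0),\quad(-1,0,-\tfrac32,0).$$
So they hold for some rational vectors with $\alpha(e)=\alpha'(e)=0$. Fix these, and let $N$ be the lattice they generate. After scaling them we may assume that the dual lattice $M$ contains $M_0$.

Let $\omega$ be a power of $3+2\sqrt2$ congruent to $1$ modulo $[M:M_0]$. Then $\omega'=\omega^{-1}$. We take $\omega$ sufficiently large in terms of $q$ and the five vectors; implied constants depend only on these data. The map
$$T=\mathrm{diag}(\omega^{20},\omega^{-20},\omega^{10},\omega^{-10})$$
is an automorphism of $M$, since $(T^{\pm1}-1)M\subset M_0$. Let $A$ be the transposed automorphism of $N$. Let $\nu\in N$ be the primitive vector on the ray through
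$$\nu_0=(\omega^6,\omega^{-6},-1,-1).$$

\begin{lem}\label{nest}
We have $g>0$ on $A\Delta^+\setminus0$, so that $A\Delta^+\cap\Delta^-=0$. The vectors $\pm\nu$ lie outside $A\Delta^+\cup\Delta^-$, and $h(Av_1)>0>h(Av_2)$.
\end{lem}
\begin{proof}
By (b) there is $k_0>0$ such that each unit vector $x\in\Delta^+$ has $|\alpha(x)|\ge k_0$ or $\beta(x)\ge k_0$. Hence $|Ax|\ge k_0\omega^{10}$, and the ratio $(|\alpha'|+|\beta'|)/|\cdot|$ is $O(\omega^{-20})$ on $A\Delta^+$. If $\beta(x)<0$, then $|Ax|\ge k_0\omega^{20}$ and $|\beta(Ax)|\le\omega^{10}$. So the directions in $A\Delta^+$ tend uniformly to $\Omega$ as $\omega\to\infty$.

The directions of $\pm\nu$ tend to $(\pm1,0,0,0)\in\Omega$, but for them the above ratio is asymptotic to $\omega^{-6}$. The directions of $Av_1$ and $Av_2$ tend to $(1,0,0,0)$ and $(-1,0,0,0)$. Now apply (a) and (c).
\end{proof}

Let $\bar\Phi$ be the fan with maximal cones $\langle u_i,u_{i'},v_j\rangle$. It projects isomorphically onto the fan of $\PP^2\times\PP^1$ in $N/\Z e$. For a subdivision $\Phi$ of $\bar\Phi$, let $\Phi^\pm$ be the join of $\Phi$ with the ray $\pm e$. Its support is $\Delta^\pm$.

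\begin{pro}\label{fans}
There are a smooth complete fan $\bar\Sigma$, a smooth projective subdivision $\Sigma$ of $\bar\Sigma$, and a subdivision $\Phi$ of $\bar\Phi$ such that:
\begin{itemize}
\item[\rm(1)] $\bar\Sigma$ contains the rays $\pm\nu$ and the fan $\bar\Phi^-\cup A\bar\Phi^+$, and two rays of this subfan span a cone of $\bar\Sigma$ only if they span a cone of the subfan;
\item[\rm(2)] $\Sigma$ contains $\Phi^-\cup A\Phi^+$.
\end{itemize}
\end{pro}
\begin{proof}
By Lemma \ref{nest}, the cones listed in (1) form a smooth fan. Complete it \cite{Su} and resolve it without changing its smooth cones. Then star subdivide the two-dimensional cones that violate (1). This gives $\bar\Sigma$.

The two linear forms in $g_-$ vanish at $e$, and the form $\alpha$ in $g_+$ vanishes at $Ae$. Replace the four forms in $g_\pm$ by nearby rational forms with these vanishing properties. We still have $g_->g_+$ on $\Delta^-\setminus0$ and $g_+>g_-$ on $A\Delta^+\setminus0$. Choose a smooth $\Phi$, with projective image in $N/\Z e$, such that $g_-$ and $g_+\circ A$ are linear on the cones of $\Phi^\pm$. The fan $\Phi^+\cup\Phi^-$ defines a $\PP^1$-bundle over a projective variety, so it has a strictly convex integral support function $\varphi$. For a large integer $K$, the convex function
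$$\max(Kg_-+\varphi,\ Kg_++\varphi\circ A^{-1})$$
equals its first argument near $\Delta^-\setminus0$ and its second near $A\Delta^+\setminus0$. Its domains of linearity therefore form a projective fan $\Sigma_1$ containing $\Phi^-\cup A\Phi^+$.

For $\vartheta\in\bar\Sigma$, define a function $f_\vartheta$ on each cone $\tau\in\Sigma_1$ by
$$f_\vartheta(x)=\min\Big\{\sum\lambda_\rho\ :\ \lambda_\rho\ge0,\ \ x-\sum\lambda_\rho\rho\in\tau\cap\vartheta\Big\},$$
where $\rho$ runs over the rays of $\tau$. These definitions agree on common faces. On $\tau$ the function is convex and rational piecewise linear, with zero set $\tau\cap\vartheta$. If $\tau\in\Phi^-\cup A\Phi^+$, it is linear, because then $\tau$ is simplicial and $\tau\cap\vartheta$ is a face of it. So $\sum_\vartheta f_\vartheta$ defines a projective subdivision of $\Sigma_1$ that refines $\bar\Sigma$ and contains $\Phi^-\cup A\Phi^+$. A projective resolution which keeps the smooth cones gives $\Sigma$.
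\end{proof}

Let $W$, $V$, $U^\pm$ be the toric varieties of $\Sigma$, $\Phi$, $\Phi^\pm$. The divisors $D_-=D_{-e}$ and $D_+=D_{Ae}$ of $W$ are disjoint. Both are identified with the toric threefold $D$ defined by $\Phi$ in $N/\Z e$, and their normal bundles are dual to each other. Put $W^\circ=W\setminus(D_+\cup D_-)$. The identity and $A$ induce open immersions
$$\iota^-\colon U^-\to W,\qquad \iota^+\colon U^+\to W,\qquad (\iota^+)^*\chi^m=\chi^{Tm},$$
which map $V$ into $W^\circ$. Let $C\subset W^\circ$ be the closure of the one-parameter subgroup $\nu$. It is a smooth rational curve that meets the toric boundary transversally, once on $D_\nu$ and once on $D_{-\nu}$.

A bar denotes the corresponding object for $\bar\Sigma$ and $\bar\Phi$. Thus $\bar D=\PP^2\times\PP^1$, and the normal bundle of $\bar D_+$ is $\O(-1,1)$.

\section{Line bundles on the toric fourfold}
The line bundles and cohomology classes of this section are defined on the barred varieties and then pulled back. Pulling back does not change their cohomology groups, so we compute on the barred varieties.

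\begin{dfn}
For a letter $s$, the set $S_s$ of {\it tiles} consists of the following quadruples $\sigma=(x;p,z,p')$:
\begin{itemize}
\item the {\it blank} tile $0=(0;0,0,0)$ and the {\it test} tile $*=(1;q+1,1,1)$;
\item $(x;0,0,0)$ for $1\le x\le q$;
\item $(x;p,\delta(s,x,p))$ for $1\le x,p\le q$.
\end{itemize}
Each $S_s$ has $r=q^2+q+2$ elements; we fix an ordering of it. The {\it weight} of $\sigma$ is $c_\sigma=(a,b)\in M_0$, where
$$a=\omega^3(p+z\omega^5+z\omega^{10}+p'\omega^{15}),\qquad b=\omega^4(x+x\omega^5).$$
\end{dfn}

Distinct tiles have distinct weights. For $\sigma\ne0$ put
$$\theta_\sigma=\big(\omega^{-20}a,\ 0,\ \omega^{-10}(b+\eta),\ \zeta\big)\in M_\R .$$
For $\sigma=*$ we take $\eta=(q+1)/\omega$ and $\zeta=-\omega^{-4}$. Substitution gives
\begin{equation}\label{test}
\theta_*(\nu_0)=\omega^4+\omega^{-4}.
\end{equation}
For the other tiles we take $\zeta=0$ and choose $\eta\in[1/\omega,2/\omega]$ so that $\theta_\sigma(\nu)\notin\Z$.

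Let $\theta$ be either $\theta_\sigma$ or $T\theta_\sigma-c_\sigma=(0,-a',\eta,\omega^{-10}\zeta-b')$. Its third coordinate is at least $\omega^{-1}$ and is $O(\omega^{-1})$, while its other coordinates are $O(\omega^{-2})$. By (c),
\begin{equation}\label{small}
0<\theta(u_i)<1,\qquad -1<\theta(v_j)<0,\qquad 0<\theta(e)<1 .
\end{equation}
On $\bar W$ define
$$L_\sigma=\O\Big(\bar D_++\sum_\rho(\lceil\theta_\sigma(\rho)\rceil-1)D_\rho\Big)\quad(\sigma\ne0),\qquad L_0=\O(\bar D_+-B),$$
where $B=B_0+D_{Av_1}+D_{Av_2}$ and $B_0=D_{v_1}+\bar D_-+D_{v_2}$. By Proposition \ref{fans}(1), the three summands of $B$ are its connected components.

By (\ref{small}), for every tile the divisor defining $L_\sigma$ has these coefficients:
$$\begin{array}{c|cccccc}
\text{ray}&u_i&v_j&-e&Au_i&Av_j&Ae\\\hline
\text{coefficient}&0&-1&-1&c_\sigma(u_i)&c_\sigma(v_j)-1&c_\sigma(e)+1 .
\end{array}$$
We therefore have identifications
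\begin{equation}\label{ident}
(\iota^-)^*L_\sigma=\O(-D_{v_1}-D_{v_2}-D_{-e}),\qquad
(\iota^+)^*L_\sigma\cong\O(-D_{v_1}-D_{v_2}+D_e),
\end{equation}
of which the second sends the rational section $\chi^m$ of $L_\sigma$ to $\chi^{Tm+c_\sigma}$. In particular $L_\sigma$ restricts on $\bar D_\pm$ to $\O(-1,-1)$, which has no cohomology. On $\bar V$ both bundles in (\ref{ident}) equal $\Lambda_V=\O(-D_{v_1}-D_{v_2})$. Put
$$\K=\{m\in M: m(u_i)\ge0,\ m(v_j)\le0\text{ for all }i,j\},$$
$$\kappa_m=[\chi^m;D_{v_1},D_{v_2}]\in H^1(V,\Lambda_V)\qquad(m\in\K).$$

\begin{lem}\label{h1}
We have $H^1(W,L_\sigma)=0$ for $\sigma\ne0$. The space $H^1(W,L_0)$ has a basis $\gamma,\gamma'$ which remains independent on $W^\circ$. On $V$ we have $(\iota^+)^*\gamma=\kappa_0$ and $(\iota^-)^*\gamma=(\iota^\pm)^*\gamma'=0$. Both classes vanish on $C$.
\end{lem}
\begin{proof}
We may replace $L_\sigma$ by $L_\sigma(-\bar D_+)$. For $\sigma\neq0$, the weight $m$ part of $H^1$ is then the reduced $H^0$ of the subcomplex of $\bar\Sigma$ spanned by the rays with $(m+\theta_\sigma)(\rho)\le0$ \cite[Theorem 9.1.3]{CLS}. The form $m+\theta_\sigma$ is nonzero by (\ref{small}). The rays on which it is negative span a deformation retract of an open hemisphere, and each ray on which it vanishes is adjacent to one of these. So the subcomplex is connected.

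The ideal sequence of $B$ gives $H^1(\O(-B))=H^0(\O_B)/k$, with basis
$$\gamma=[1;D_{Av_1},B_0\cup D_{Av_2}],\qquad\gamma'=[1;B_0,D_{Av_1}\cup D_{Av_2}].$$
The same sequence on $\bar W^\circ$, where all regular functions are constant, shows that they stay independent. Their restrictions are read off from the cocycles.
\end{proof}

\begin{lem}\label{transfer}
For each tile $\sigma$ and each $m\in\K$ there is a class $\lambda(\sigma,m)\in H^1(W^\circ,L_\sigma)$ of torus weight $m$ such that:
\begin{itemize}
\item[\rm(1)] $(\iota^-)^*\lambda(\sigma,m)=\kappa_m$;
\item[\rm(2)] $(\iota^+)^*\lambda(\sigma,m)$ is $\kappa_{Tm+c_\sigma}$ if $Tm+c_\sigma\in\K$, and is zero otherwise;
\item[\rm(3)] $\lambda(\sigma,m)|_C\ne0$ if and only if $\sigma=*$ and $(m+\theta_*)(\nu)=0$.
\end{itemize}
\end{lem}
\begin{proof}
Call a ray of $\bar W^\circ$ {\it polar} if the section $\chi^m$ of $L_\sigma$ has a pole on its divisor. We claim that $h$ vanishes on no polar ray, and has the same sign on adjacent polar rays. All cones of $\bar W^\circ$ lie in $\Delta^+$, and $\Delta^+\cap\{h=0\}=\langle u_1,u_2,u_3\rangle$. So if the claim fails, this cone contains a point $x\neq0$ that is a polar ray or a positive combination of two adjacent polar rays.

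For $\sigma\ne0$, polar means $(m+\theta_\sigma)(\rho)\le0$. Hence $(m+\theta_\sigma)(x)\le0$, contrary to $(m+\theta_\sigma)(u_i)>0$. For $\sigma=0$, a polar ray has $m(\rho)\le0$, and equality is possible only for the four rays $v_j$, $Av_j$. These are pairwise nonadjacent and $h$ does not vanish on them. Hence $m(x)<0$, contrary to $m(u_i)\ge0$. This proves the claim.

Let $Q_1$ and $Q_2$ be the unions of the polar divisors with $h>0$ and with $h<0$. They are disjoint, and we put $\lambda(\sigma,m)=[\chi^m;Q_1,Q_2]$. Then (1) is clear. The first case of (2) follows from $h(Av_1)>0>h(Av_2)$. Any two rays of $\bar\Phi$ other than the pair $v_1,v_2$ are adjacent. So if $Tm+c_\sigma\notin\K$, the polar divisor of the section $\chi^{Tm+c_\sigma}$ of $\Lambda_V$ is connected or empty, and the class vanishes.

The restriction to $C$ vanishes unless both $\nu$ and $-\nu$ are polar. This is impossible for $\sigma=0$. For $\sigma\ne0$ it means $(m+\theta_\sigma)(\nu)=0$, which forces $\sigma=*$. In that case $\chi^m|_C$ has no zeros, one simple pole on $Q_1$, and one on $Q_2$. It then represents a generator of $H^1(\PP^1,\O(-2))$.
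\end{proof}

The next lemma connects condition (3) with the recursion.

\begin{lem}\label{digits}
Fix $w$. Let $\sigma_i\in S_{s_i}$ $(i\ge0)$ be tiles, almost all blank, and put $m^{(i)}=\sum_{j\ge i}T^{j-i}c_{\sigma_j}$. Then $(m^{(0)}+\theta_*)(\nu)=0$ if and only if
\begin{equation}\label{run}
\sigma_i=(y_i;y_{2i},y_{2i+1},y_{2i+2})\quad\text{for all }i .
\end{equation}
Such a sequence exists if and only if $w\in H$. For it, $\sigma_i$ is blank exactly when $i\ge2J(w)$, and every $m^{(i)}$ lies in $\K$.
\end{lem}
\begin{proof}
Write $\sigma_i=(x_i;p_i,z_i,p_i')$ and define digits
$$d_0=1,\quad(d_{4i+1},\dots,d_{4i+4})=(p_i,z_i,z_i,p'_i),\qquad \tilde d_{2i}=\tilde d_{2i+1}=x_i .$$
By (\ref{test}) and the definition of the weights,
$$(m^{(0)}+\theta_*)(\nu_0)=\sum_{n\ge0}(d_n-\tilde d_n)(\omega^{5n+4}+\omega^{-5n-4}).$$
Since $|d_n-\tilde d_n|\le q+1$, the last nonzero term dominates the others. So the sum vanishes if and only if $d=\tilde d$, that is,
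$$x_0=1,\qquad (x_{2i},x_{2i+1},x_{2i+2})=(p_i,z_i,p'_i)\quad\text{for all }i.$$
As $x_{2i}\le q$, this excludes the test tile. The definition of the other tiles then says precisely that $(x_i)$ satisfies (\ref{rec}). Together with Lemma \ref{machine}, this proves everything but the last assertion.

For $i\ge 2J$ we have $m^{(i)}=0$. For $i<2J$ put $n=2J-1-i$ and write $m^{(i)}=(a,b)$. Since $x_{2J-1}\ge1$, we have $b\ge\omega^{10n+9}$. Only the tiles $\sigma_j$ with $j\le J-1$ contribute to $a$, and $p'_{J-1}=0$. Hence
$$0\le a\le2q\,\omega^{20(J-1-i)+13}\le2q\,\omega^{10n+3}.$$
Also $a',b'=O(\omega^{-3})$. So the direction of $m^{(i)}$ is within $O(\omega^{-6})$ of $(0,0,1,0)$, uniformly in $w$ and $i$. By (c), $m^{(i)}\in\K$.
\end{proof}

Finally we need a curve that detects extensions between the $L_\sigma$.

\begin{lem}\label{curve}
There is a smooth projective curve $\Gamma\subset W^\circ$ with the following property. For any two distinct tiles $\sigma,\tau$, the bundle $L=L_\sigma^{-1}\otimes L_\tau$ has $H^0(\Gamma,L)=0$, and $H^1(W,L)\to H^1(\Gamma,L)$ is injective.
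\end{lem}
\begin{proof}
Let $W^1$ be the toric variety whose fan consists of the rays of $\bar W^\circ$. It is open in $W^\circ$. If $\chi^m$ is a section of $L$ on $W^1$, then $m\ge0$ on the five vectors $u_i,v_j$, so $m=0$. Then $c_\tau-c_\sigma\ge0$ on these vectors, which is impossible. Thus $H^0(W^1,L)=0$.

The space $E_L=H^1(\bar W,L)$ injects into $H^1(\bar W^\circ,L)$, because $L$ is trivial on $\bar D_\pm$ and positive powers of their normal bundles have no sections. It injects further into $H^1(W^1,L)$, because $\bar W^\circ\setminus W^1$ has codimension two. So the universal extension $0\to L\to\mathcal G_L\to E_L\otimes\O\to0$ has no sections on $W^1$.

Choose a rational polytope whose facet normals are the rays of $W^1$. It defines a normal projective compactification of $W^1$ with complement of codimension two. On it each $\mathcal G_L$ extends to a reflexive sheaf without sections. For a reflexive sheaf $\mathcal G$ on a normal projective variety of dimension at least two, $H^1(\mathcal G(-d))=0$ for $d\gg0$ (Enriques--Severi--Zariski). Moreover a general hypersurface section is normal and $\mathcal G$ stays reflexive on it. Cutting three times, we obtain a smooth projective curve $\Gamma\subset W^1$ with $H^0(\Gamma,\mathcal G_L)=0$ for all the finitely many $L$. This gives both assertions.
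\end{proof}

\section{Cycles of toric fourfolds}
Fix a word $w$. Take copies $W_l$ $(l\in\Z/P)$ of $W$, and glue $D_+\subset W_{l+1}$ to $D_-\subset W_l$ along a copy $D_l$ of $D$. The result is a proper $d$-semistable simple normal crossing variety $Y$. Its {\it boundary divisors} are the following Cartier divisors: $D_\rho\subset W_l$ for each ray $\rho$ outside $\Phi^-\cup A\Phi^+$, and the union of $D_{A\rho}\subset W_{l+1}$ and $D_\rho\subset W_l$ for each ray $\rho$ of $\Phi$. We call $\rho$ the {\it type} of the divisor. By Proposition \ref{fans}(1), distinct divisors of one type are disjoint. We write $\Gamma_l$ for the copy of $\Gamma$ in $W_l$, and we place $C$ in $W_{P-1}$ only.

Let $\U$ be the smooth toric variety whose fan in $N\oplus\Z$ is the join of $\Phi\times0$ with the cone $\langle(0,1),(e,1)\rangle$. The function $t=\chi^{(0,1)}$ is locally $Z_1Z_2$, and its zero fiber is $U^+\cup_DU^-$. The complement of $U^-$ is $V\times\mathbf A^1$, where $\chi^m$ on $V$ corresponds to $\chi^{(m,0)}$. The complement of $U^+$ is also $V\times\mathbf A^1$, where now $\chi^m$ corresponds to $\chi^{(m,-m(e))}$.

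Let $\mathbf t=(t_l)\in\m^P$, and let $\U_l$ be the base change of $\U$ to $R$ by $t\mapsto t_l$. Off $D$ it is a disjoint union of two copies $V^+_R$ and $V^-_R$ of $V_R$. Glue these to $(W^\circ_{l+1})_R$ by $\iota^+$ and to $(W_l^\circ)_R$ by $\iota^-$. We get a deformation $\Y(\mathbf t)$ of $Y$, in which all boundary divisors deform flatly.

\begin{lem}\label{versal}
Every deformation of $Y$ over $R$ in which all boundary divisors deform flatly is isomorphic to some $\Y(\mathbf t)$.
\end{lem}
\begin{proof}
The functor of deformations of $Y$ with these divisors satisfies Schlessinger's conditions $(H_1)$ and $(H_2)$ \cite{Sc}. The parameters $t_l$ are unobstructed, so by induction on the length of $R$ it suffices to show that they fill out its tangent space. They map onto $H^0(\mathcal T^1_Y)=k^P$. The kernel of the map from the tangent space to $H^0(\mathcal T^1_Y)$ is $H^1(Y,\Theta)$, where $\Theta$ is the sheaf of derivations preserving the boundary divisors. We have an exact sequence
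$$0\to\Theta\to\bigoplus_l N\otimes\O_{W_l}\to\bigoplus_l(N/\Z e)\otimes\O_{D_l}\to0,$$
where the last map is induced by $(n_l)\mapsto(A^{-1}n_{l+1}-n_l)$. It is onto on global sections, since $1$ is not an eigenvalue of $A^P$. As $H^1(\O_W)=0$, we get $H^1(Y,\Theta)=0$.
\end{proof}

Let $\Lambda$ be the pull-back to $\U$ of the line bundle $\O(\bar U^--D_{v_1}-D_{v_2})$ on $\bar\U$. Off $U^-$ it equals $\Lambda_V$. Off $U^+$ we identify it with $\Lambda_V$ by multiplication by $t$. Its restrictions to $U^\pm$ are then the bundles (\ref{ident}). For $m\in\K$, the class $[\chi^{(m,0)};D_{v_1},D_{v_2}]\in H^1(\U_l,\Lambda)$ restricts to
\begin{equation}\label{neck}
\kappa_m\ \text{ on }V_R^+,\qquad t_l^{m(e)+1}\kappa_m\ \text{ on }V_R^-.
\end{equation}
Note that $m(e)\ge0$.

Fix $G\in GL_r(\Q)$ with no zero entry, and let $\mathbf G=(G_l)$ be lifts of $G$ to $GL_r(R)$. We define a vector bundle $\E(\mathbf G)$ on $\Y(\mathbf t)$. It is $\bigoplus_{\sigma\in S_{s_l}}L_\sigma$ on $(W_l^\circ)_R$ and $\Lambda^{\oplus r}$ on $\U_l$. The gluing map from $\Lambda^{\oplus r}$ is the identity on $V_R^+$ and $G_l$ on $V_R^-$. Let $E$ be its restriction to $Y$. Then $E|_{W_l}=\bigoplus_{\sigma\in S_{s_l}}L_\sigma$.

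\begin{lem}\label{bundles}
Let $\E$ be a deformation of $E$ on $\Y(\mathbf t)$. Suppose that for each $l$ and each $\sigma\in S_{s_l}$, the subbundle $L_\sigma|_{\Gamma_l}$ lifts to a subbundle of $\E$ along some flat deformation of $\Gamma_l$ in $\Y(\mathbf t)$. Then $\E\cong\E(\mathbf G)$, as a deformation, for some $\mathbf G$.
\end{lem}
\begin{proof}
Let $I\subset R$ be an ideal of length one. By induction $\E\cong\E(\mathbf G)$ modulo $I$, and the two bundles differ by a class $\xi\in H^1(Y,\mathcal End\,E)$. Along the given deformation of $\Gamma_l$, both have a subbundle lifting $L_\sigma$. These agree modulo $I$, since $H^0(\Gamma_l,\mathcal Hom(L_\sigma,E/L_\sigma))=0$. Comparing the obstructions to lifting this subbundle, we see that $\xi$ maps to zero in $H^1(\Gamma_l,\mathcal Hom(L_\sigma,E/L_\sigma))$.

By Lemma \ref{curve}, all off-diagonal entries of $\xi|_{W_l}$ vanish. The diagonal entries lie in $H^1(\O_W)=0$. So $\xi$ dies on the normalization of $Y$, and comes from $\bigoplus_lH^0(D_l,\mathcal End\,E)=\bigoplus_l\mathfrak{gl}_r(k)$. It is therefore removed by changing the $G_l$ by matrices with entries in $I$.
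\end{proof}

We now compute the obstruction. If $w\notin H$, put $\mu_w=0$. If $w\in H$, let $m^{(i)}$ be the weights attached to (\ref{run}), and put
\begin{equation}\label{mu}
\mu_w(\mathbf t)=\prod_{i=0}^{2J(w)}t_{i-1}^{\,m^{(i)}(e)+1}.
\end{equation}

\begin{pro}\label{key}
There is a unique $\varepsilon\in H^1(Y,E)$ that restricts to $\gamma$ on every $W_l$. For any $\mathbf t$ and $\mathbf G$ the following hold.
\begin{itemize}
\item[\rm(1)] For each ideal $I$ of $R$, the map $H^1(\E(\mathbf G))\to H^1(\E(\mathbf G)\otimes R/I)$ is onto.
\item[\rm(2)] Let $\tilde\varepsilon\in H^1(\E(\mathbf G))$ be a lift of $\varepsilon$, and $C'\subset\Y(\mathbf t)$ a flat deformation of $C$. Then $\tilde\varepsilon|_{C'}=0$ if and only if $\mu_w(\mathbf t)=0$.
\end{itemize}
\end{pro}
\begin{proof}
{\sc Step 1}: Construction of classes. A {\it path from $l$} is a sequence of tiles $\sigma^0=0,\sigma^1,\dots,\sigma^n$, with $n\ge1$ and $\sigma^j\in S_{s_{l-j}}$, such that the weights
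$$m_1=0,\qquad m_{j+1}=Tm_j+c_{\sigma^j}\quad(1\le j<n)$$
lie in $\K$. To it we attach the class
\begin{equation}\label{path}
\prod_{j=1}^n\Big((G_{l-j})_{\sigma^j\sigma^{j-1}}\ t_{l-j}^{\,m_j(e)+1}\Big)\cdot\lambda(\sigma^n,m_n)\quad\text{on }(W^\circ_{l-n})_R .
\end{equation}
Its coefficient lies in $\m^n$, so only finitely many of these classes are nonzero. Let $\gamma_l$ be the sum of $\gamma$, placed on $(W_l^\circ)_R$, and the classes of all paths from $l$. Let $\gamma'_l$ be $\gamma'$ placed on $(W_l^\circ)_R$.

By Lemmas \ref{h1} and \ref{transfer} and by (\ref{neck}), the restrictions of these classes to $\U_i\setminus D_i$ extend to $\U_i$ for every $i$. The local cohomology sequence
$$H^1(\Y(\mathbf t),\E(\mathbf G))\to\bigoplus_iH^1((W_i^\circ)_R,\E(\mathbf G))\to\bigoplus_iH^2_{D_i}(\U_i,\Lambda^{\oplus r})$$
shows that $\gamma_l$ and $\gamma'_l$ extend to $\Y(\mathbf t)$. Choose extensions and give them the same names.

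{\sc Step 2}: Generation. Since $H^0(D_l,E)=0$, the space $H^1(Y,E)$ injects into $\bigoplus_lH^1(W_l,E)$. By Lemma \ref{h1}, the reductions of $\gamma_l,\gamma_l'$ modulo $\m$ map to the basis formed by the copies of $\gamma,\gamma'$. So they are a basis of $H^1(Y,E)$, and $\varepsilon$ is the reduction of $\sum\gamma_l$. By induction on the length of $R$, the classes $\gamma_l,\gamma'_l$ generate $H^1(\E(\mathbf G))$. The same holds over $R/I$, which proves (1). Moreover
$$\tilde\varepsilon=\sum f_l\gamma_l+\sum f_l'\gamma'_l,\qquad f_l\in1+\m .$$

{\sc Step 3}: Restriction to $C'$. The normal bundle of $C$ is $(N/\Z\nu)\otimes\O_C$. Hence the orbit map from the torus to the Hilbert scheme is smooth at the identity, and $C'$ is a translate of $C_R$. Translation multiplies each weight vector by a unit. So the classes $\gamma$, $\gamma'$ vanish on $C'$, and by Lemma \ref{transfer}(3) a class (\ref{path}) can survive on $C'$ only if
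$$l-n\equiv-1\pmod P,\qquad\sigma^n=*,\qquad(m_n+\theta_*)(\nu)=0 .$$
Put $\sigma_i=\sigma^{n-1-i}$ for $0\le i\le n-2$, and $\sigma_i=0$ for larger $i$. Then $\sigma_i\in S_{s_i}$ and $m_j=m^{(n-j)}$.

By Lemma \ref{digits}, there is no such path if $w\notin H$. If $w\in H$, there is exactly one for each $n\ge2J+1$, and no other. All of these end with the same class $\lambda(*,m^{(0)})$, whose restriction to $C'$ spans a free $R$-module of rank one. The entries of the $G_l$ are units. So the coefficient for $n=2J+1$ is a unit times $\mu_w(\mathbf t)$, and the coefficients for larger $n$ lie in $\m\,\mu_w(\mathbf t)$. Thus $\tilde\varepsilon|_{C'}$ is a unit times $\mu_w(\mathbf t)\,\lambda(*,m^{(0)})|_{C'}$, which proves (2).
\end{proof}

\section{Smoothings}
Let $0\to E\to F\to\O_Y\to0$ be the extension with class $\varepsilon$. It splits along $C$, because $\gamma|_C=0$; fix a splitting. In $\PP(F)$ consider the following subvarieties:
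\begin{itemize}
\item[(i)] the divisor $\PP(E)$;
\item[(ii)] for each type, the inverse image of the union of the boundary divisors of that type;
\item[(iii)] the section over $C$ given by the splitting.
\end{itemize}
Place them in different fibers of $\PP(F)\times\PP^1\to\PP^1$, over fixed rational points, and blow them up. In the exceptional divisor over (i), the inverse images of the curves $\PP(L_\sigma|_{\Gamma_l})$ are disjoint ruled surfaces. Blow these up too, and call the result $X(w)$.

Each center has codimension at least two. Each is either smooth and disjoint from the double locus, or transversal to it with smooth components. So $X(w)$ is a proper simple normal crossing variety of dimension $r+5$ without triple points. Its component over $W_l$ is a smooth projective rational variety $X_{s_l}$ that depends only on the letter $s_l$; recall that $W_{P-1}$ is the only component with the letter $\#$.

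The extension $F$ splits uniquely over $D_l$. Hence the divisors over $D_+$ and $D_-$ are identified, by the identity and by $G$ respectively, with one fixed blow-up of $\PP(\Lambda|_D^{\oplus r}\oplus\O_D)\times\PP^1$. Their normal bundles are pulled back from those of $D_\pm$, so they are dual to each other. Thus $X(w)$ is $d$-semistable, and it is a cycle as described in \S 1.

\begin{thm}\label{main}
The following are equivalent.
\begin{itemize}
\item[\rm(1)] $w\notin H$.
\item[\rm(2)] $X(w)$ has an infinitesimal smoothing of every order over $k$.
\item[\rm(3)] $X(w)$ has a formal smoothing over $k$.
\item[\rm(4)] $X(w)_\C$ has an analytic smoothing.
\item[\rm(5)] $X(w)_\C$ has an analytic smoothing with smooth total space.
\end{itemize}
If $w\in H$, an infinitesimal smoothing of order $n$ exists if and only if $n<\deg\mu_w$.
\end{thm}

For the proof we recall a standard stability lemma (cf.\ \cite{Ra}).

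\begin{lem}\label{stable}
Let $f\colon Z'\to Z$ be a proper morphism of algebraic $k$-schemes with $f_*\O_{Z'}=\O_Z$ and $R^1f_*\O_{Z'}=0$. Let $\mathcal Z'$ be a deformation of $Z'$ over $R$.
\begin{itemize}
\item[\rm(1)] The sheaf $f_*\O_{\mathcal Z'}$ defines a deformation $\mathcal Z$ of $Z$, and $f$ extends to $\mathcal Z'\to\mathcal Z$.
\item[\rm(2)] Suppose $f$ is the blow-up of a regularly embedded $Q\subset Z$ of codimension at least two. Then the exceptional divisor $\Xi$ lifts to a flat Cartier divisor of $\mathcal Z'$, which maps into a flat deformation of $Q$ in $\mathcal Z$.
\end{itemize}
\end{lem}
\begin{proof}
By induction on length, $R^1f_*(\O_{\mathcal Z'}\otimes_R\mathfrak n)=0$ for every finite $R$-module $\mathfrak n$. So the functor $\mathfrak n\mapsto f_*(\O_{\mathcal Z'}\otimes_R\mathfrak n)$ is exact, and equals $f_*\O_{\mathcal Z'}\otimes_R\mathfrak n$. This gives (1).

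The obstructions to lifting $\Xi$ lie in $H^1(\O_\Xi(\Xi))$. This group vanishes, since $\O_\Xi(\Xi)$ is $\O(-1)$ on the fibers of $\Xi\to Q$. Applying (1) to $\Xi\to Q$ gives a deformation of $Q$ with a morphism to $\mathcal Z$. That morphism is a closed immersion modulo $\m$, hence a closed immersion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
{\sc Step 1}: Suppose $\mathbf t\in\m^P$ satisfies $\mu_w(\mathbf t)=0$. We construct a deformation of $X(w)$ that is locally $Z_1Z_2=t_l$ along its $l$-th double divisor. Take all $G_l=G$. By Proposition \ref{key}, $F$ lifts to an extension $\F$ of $\O$ by $\E(\mathbf G)$ on $\Y(\mathbf t)$, and $\F$ splits along $C_R$. The bundle $\E(\mathbf G)|_{C_R}$ is constant, so its sections over any quotient of $R$ lift. Hence the chosen splitting lifts.

Thus all the centers deform flatly. Near the double locus, those that meet it are cut out by coordinates other than $Z_1,Z_2$. Blowing them up gives the required deformation. By Proposition \ref{key}(1) and the remark on sections, these choices can be made compatibly along any tower of surjections of rings.

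{\sc Step 2}: Conversely, let $\X$ be any deformation of $X(w)$ over $R$. We find $\mathbf t\in\m^P$ with $\mu_w(\mathbf t)=0$ such that $\X$ is locally $Z_1Z_2=t_l$ at a general point of the $l$-th double divisor.

Apply Lemma \ref{stable} to the two blow-ups and to the projections onto $\PP(F)$ and $Y$. We get morphisms $\X\to\Pi\to\Y$, where $\Pi$ and $\Y$ deform $\PP(F)$ and $Y$. The deformed centers (i)--(iii) embed in $\Pi$, since they do so modulo $\m$. Contracting the fibers of the centers (ii) by Lemma \ref{stable}(1), we get flat deformations of all boundary divisors in $\Y$. By Lemma \ref{versal}, $\Y=\Y(\mathbf t)$ for some $\mathbf t$. By the fiberwise criterion of flatness, $\X\to\Y$ is smooth wherever $X(w)\to Y$ is. This gives the asserted local form.

Likewise $\Pi\to\Y$ is smooth with fibers $\PP^r$, and the deformed center (i) is a relative hyperplane. The direct image of its line bundle is locally free and has a nowhere vanishing section. Dualizing, we get a deformation $0\to\E\to\F\to\O_\Y\to0$ of our extension, such that $\Pi=\PP(\F)$ and the hyperplane is $\PP(\E)$.

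Each deformed ruled surface lies in the deformed exceptional divisor over (i). Indeed, the line bundle of that divisor has degree $-1$ on the rulings, so it has no sections on the surface. Contracting the rulings gives a deformation of $\PP(L_\sigma|_{\Gamma_l})$ inside $\PP(\E)$. This is a subbundle of $\E$ along a deformation of $\Gamma_l$. By Lemma \ref{bundles}, $\E=\E(\mathbf G)$ for some $\mathbf G$.

Finally, the deformed center (iii) is a section of $\PP(\F)\setminus\PP(\E)$ over a deformation $C'$ of $C$. So $\F$ splits along $C'$, and Proposition \ref{key}(2) gives $\mu_w(\mathbf t)=0$.

{\sc Step 3}: Let $R=k[t]/(t^{n+1})$. The relative singular subscheme of $Z_1Z_2=t_l$ has annihilator $(t_l)$ in $R$. So for an infinitesimal smoothing, Step 2 gives $(t_l)=(t)$ for all $l$. Together with Step 1, this shows that one of order $n$ exists if and only if $\mu_w(t,\dots,t)=0$ in $R$. This proves the last assertion and $(1)\Leftrightarrow(2)$.

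For a formal smoothing there is a fixed $j$ such that $t^j\in(t_l)$ for all $l$ and $n$. If $w\in H$, this gives $t^{j\deg\mu_w}=0$ in $k[t]/(t^{n+1})$ for every $n$, which is absurd. So $(3)\Rightarrow(1)$.

If $w\notin H$, Step 1 with all $t_l=t$ gives a formal smoothing over $\Q$ that is locally $Z_1Z_2=t$. So $(1)\Rightarrow(3)$. This smoothing is induced by a formal arc in the Kuranishi space of $X(w)_\C$ \cite{Gr}. By Artin approximation \cite{Ar}, some convergent arc agrees with it modulo $t^2$. The total space of the resulting family is smooth along the central fiber. After shrinking the disc, the total space and the other fibers are smooth. So $(1)\Rightarrow(5)$.

The implication $(5)\Rightarrow(4)$ is trivial. By the Nullstellensatz, an analytic smoothing gives a formal smoothing over $\C$, so $(4)\Rightarrow(1)$.
\end{proof}

In the corollaries, a variety is presented by a finite affine covering with gluing maps. Such a presentation of $X(w)$ is computable from $w$, since $X_0,X_1,X_\#$ are fixed.

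\begin{cor}\label{cor1}
There is an integer $d$ such that the following hold for the class of proper $d$-semistable simple normal crossing varieties over $\Q$ of dimension $d$ with projective rational components.
\begin{itemize}
\item[\rm(1)] None of the properties {\rm(2)--(5)} of Theorem \ref{main} is decidable. There is not even an algorithm that halts exactly on the varieties having the property.
\item[\rm(2)] There is no computable function $n(X)$ such that an infinitesimal smoothing of order $n(X)$ guarantees infinitesimal smoothings of all orders.
\end{itemize}
\end{cor}
\begin{proof}
Let $H$ be the halting set. Its complement is not recursively enumerable, which gives (1). For $w\in H$ we have $\deg\mu_w>2J(w)$ by (\ref{mu}), so a function as in (2) would satisfy $n(X(w))>2J(w)$. One could then decide whether $w\in H$ by computing that many terms of (\ref{rec}).
\end{proof}

\begin{cor}\label{cor2}
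There is a proper $d$-semistable normal crossing variety over $\Q$ which is smoothable if and only if ZFC is consistent, this equivalence being provable in ZFC. So if ZFC is consistent, the variety is smoothable but ZFC does not prove it.
\end{cor}
\begin{proof}
Apply the construction to a machine that ignores its input and searches for a contradiction in ZFC. Then use G\"odel's second incompleteness theorem.
\end{proof}

\begin{rem}\label{scope}
The smoothings above are formal or analytic; we do not claim that they are algebraic. Leaving the projective category is essential to the method. If $X$ is projective and $H^2(\O_X)=0$, a sufficiently ample line bundle extends with its sections to every deformation. Smoothability can then be read off from a Hilbert scheme, and is decidable. Since $H^2(\O_{X(w)})=0$, the varieties $X(w)$ used in Corollary \ref{cor1} cannot all be projective. The case of projective $X$ with $H^2(\O_X)\ne0$ is not settled here, and we have not tried to minimize the dimension.
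\end{rem}

\end{document}
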